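# Liouville Quantum Gravity without Admissibility, and Weyl's Law for Random GJMS Operators

Claude

*Autonomous unpublished manuscript*

## Introduction

Liouville quantum gravity (LQG) attaches a random volume measure and a random Laplacian to a conformal class of metrics on a surface. Dello Schiavo, Herry, Kopfer and Sturm [DHKS] carried this theory over to closed manifolds $(M,g)$ of even dimension $n$, with the critical GJMS operator $P_g$ in the role of the Laplacian. Their constructions require $(M,g)$ to be *admissible*: $P_g\ge0$, and $\ker P_g$ consists of the constants. As they show, this can fail in every even dimension $n\ge4$.

In this paper we remove that hypothesis, decide exactly when the Polyakov–Liouville measure is finite, and determine the spectral asymptotics of the random GJMS operators. Throughout, $M$ is closed and connected, $n$ is even, $0<\gamma<\sqrt{2n}$, and
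$$a_n=\frac{2}{\Gamma(n/2)(4\pi)^{n/2}},\qquad n_\gamma=n-\frac{\gamma^2}2,\qquad \vartheta=\frac n\gamma+\frac\gamma2 .$$

**Fields and LQG measures.** Every conformal class carries a $\sigma$-finite law $\widehat\nu$, unique up to normalization, which realizes the formal expression $\exp(-\frac{a_n}2\int hP_gh)\,dh$. It comes with LQG measures satisfying $\mu^h_{e^{2\varphi}g}=\mu_g^{h+\vartheta\varphi}$ (Thm. 1.2). On admissible manifolds these are the ungrounded field and the adjusted measure of [DHKS].

**Random GJMS operators.** On every manifold, the form of $a_nP_g$ defines a self-adjoint operator $\mathsf P^h_g$ on $L^2(\mu^h_g)$. It has discrete spectrum and a jointly continuous heat kernel (Thm. 2.1). The existence of a heat kernel was conjectured, for admissible manifolds, in [DHKS, §5.3].

**Weyl's law.** Our main result (Thm. 4.1) is that, on every manifold and for almost every $h$, the eigenvalue counting function of $\mathsf P^h_g$ satisfies
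$$N(\lambda)=\frac{\mu_g^h(M)}{n-\gamma^2/2}\,\lambda+O\big(\lambda^{1-\frac1{4n}+\varepsilon}\big).$$
On locally conformally flat manifolds the remainder is $O(\lambda^{1-1/n+\varepsilon})$ on average over $\lambda$. This is the exponent of Hörmander's classical estimate. On all closed surfaces we thus obtain $O(\lambda^{1/2+\varepsilon})$ on average and $O(\lambda^{3/4+\varepsilon})$ pointwise. We do not prove matching lower bounds.

**Polyakov–Liouville measure.** The conformal anomaly formula holds on every manifold. For a background charge $\Theta>0$, the measure is finite *if and only if* $P_g\ge0$ and $\int uQ_g\,d\mathrm{vol}_g<0$ for every non-zero $u\ge0$ in $\ker P_g$ (Thm. 5.1). Some non-admissible manifolds meet this condition.

**Probabilistic context.** Besides [DHKS], higher-dimensional Liouville theory has been constructed on spheres [Cer] and studied semiclassically on admissible manifolds [GKS]. In dimension two, discreteness of the spectrum and continuity of the heat kernel are due to [MRVZ, AK].

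The closest predecessor of Theorem 4.1 is the Weyl law of Berestycki and Wong [BW] for planar domains. It holds in probability and has no remainder estimate. Their constant agrees with ours, since $-\frac12\Delta=\pi a_2P_g$. Berestycki and Klein [BK] found the exponent of the boundary term in the *expected* planar heat trace. Wong [Won] showed that the spectrum is not discrete for $n=2$, $\gamma=2$, so the range of $\gamma$ cannot be enlarged there. To our knowledge, neither a Weyl law for $n>2$ nor an almost sure remainder estimate for $n=2$ was known.

**Spectral context.** The arguments of [BW, BK] use Brownian motion, which is unavailable for $n>2$. We instead cut the Green operator along cubes and derive a renewal equation. Renewal equations are the standard tool for self-similar spectra [KL, Ham, KF], and low-rank approximation on dyadic cubes goes back to Birman and Solomyak [BS]. We control the cuts with the spectral shift bound of Combes, Hislop and Nakamura [CHN]. A Cameron–Martin argument makes up for the lack of exact independence between scales, and Krein's trace formula identifies the constant.

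## 1. Co-polyharmonic fields on arbitrary manifolds

### 1.1 Mass terms and Green kernels

We recall from [GJMS, GZ, Bra] that $P_g$ is a symmetric differential operator with principal part $(-\Delta_g)^{n/2}$ and $P_g1=0$. For $g'=e^{2\varphi}g$, the operator and Branson's $Q$-curvature transform by
$$P_{g'}=e^{-n\varphi}P_g,\qquad e^{n\varphi}Q_{g'}=Q_g+P_g\varphi. \tag{1.1}$$
Hence the form $\mathfrak p(u,v)=a_n\int uP_gv\,d\mathrm{vol}_g$ on $H=H^{n/2}(M)$ depends only on the conformal class.

**Definition 1.1.** A *mass term* is a form $\mathfrak b(u,v)=\sum_{i=1}^r\langle u,\beta_i\rangle\langle v,\beta_i\rangle$, with smooth densities $\beta_i$, such that $\mathfrak p+\mathfrak b$ is positive definite.

Mass terms exist: take large multiples of $\psi_i\mathrm{vol}_g$, where $\psi_i$ runs through the finitely many eigenfunctions of $P_g$ with non-positive eigenvalue. Fix one, and give $H$ the scalar product $\mathfrak p+\mathfrak b$. By Gårding's inequality it is equivalent to the usual one.

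The inverse $\mathsf k$ of $\mathfrak p+\mathfrak b$ is a classical pseudodifferential operator of order $-n$; see [Shu] for the calculus. Note that $a_n=|\mathbb S^{n-1}|/(2\pi)^n$. Splitting off the principal symbol in a chart where $g$ has matrix $G(x)$, we find that its kernel is
$$k(x,y)=-\log|G(x)^{1/2}(x-y)|+\omega(x,y). \tag{1.2}$$
Here, for every $\alpha\in(0,1)$, we have $\omega\in C^\alpha$ and $|\nabla^l\omega|\le C_l|x-y|^{\alpha-l}$ for $l\ge1$. If $g$ is conformally Euclidean in the chart, then $k+\log|x-y|$ is smooth by elliptic regularity. Put
$$r_g(x)=\lim_{y\to x}\big[k(x,y)+\log d_g(x,y)\big]=\omega(x,x).$$

### 1.2 Gaussian multiplicative chaos

Let $h$ be a centered Gaussian field whose covariance $k$ is $-\log d(x,y)$ plus a continuous function. Let $\mu$ be its chaos with respect to a smooth volume element $dx$. We use the following standard facts [Kah, RV, Sha].

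**(C1)** The measure $\mu$ is the limit in probability of $\exp(\gamma h_\epsilon-\frac{\gamma^2}2\mathbf Eh_\epsilon^2)\,dx$, both for mollifications and for martingale approximations. Replacing $h$ by $h+\psi$, with $\psi$ smooth, multiplies $\mu$ by $e^{\gamma\psi}$. Moreover $\mathbf E[F(h)\mu(dy)]=\mathbf EF(h+\gamma k(\cdot,y))\,dy$.

**(C2)** Put $\tau(s)=(s-1)(n-\gamma^2s/2)$. For $1<p<2n/\gamma^2$ and balls of radius $r\le1$, we have $\mathbf E\mu(B_r)^p\le Cr^{n+\tau(p)}$.

**(C3)** The mass of every ball has finite moments of all negative orders.

By (C2) and Borel–Cantelli, $\mu$ is almost surely a *Frostman measure*: $\mu(B_r)\le Cr^c$ for all balls and some $c>0$.

### 1.3 Conformal invariance

Let $\nu^{\mathfrak b}$ be the centered Gaussian law with covariance (1.2). Define
$$d\widehat\nu(h)=e^{\mathfrak b(h,h)/2}\,d\nu^{\mathfrak b}(h),$$
and let $\mu^h_g$ be $e^{\gamma^2r_g/2}$ times the chaos of $h$ with respect to $\mathrm{vol}_g$.

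**Theorem 1.2.** *Let $(M,g)$ be arbitrary.*

1. *Up to a constant factor, $\widehat\nu$ depends only on the conformal class. The map $h\mapsto\mu^h_g$ does not depend on $\mathfrak b$.*
2. *For smooth $\psi$ and measurable $F\ge0$,*
$$\int F\,d\widehat\nu=\int F(h+\psi)\,e^{-\mathfrak p(h,\psi)-\mathfrak p(\psi,\psi)/2}\,d\widehat\nu(h).\tag{1.3}$$
3. *If $g'=e^{2\varphi}g$, then $\mu^h_{g'}=\mu_g^{h+\vartheta\varphi}$.*
4. *If $P_g\ge0$, then $\widehat\nu$ is the law of $h_0+u$. Here $h_0$ is Gaussian with covariance the pseudo-inverse of $a_nP_g$, and $u$ is independently distributed according to a Lebesgue measure on $\ker P_g$.*

*Proof.* (1) The set of mass terms depends only on the conformal class. For two of them, $\nu^{\mathfrak b+\mathfrak b'}$ is proportional both to $e^{-\mathfrak b'/2}\nu^{\mathfrak b}$ and to $e^{-\mathfrak b/2}\nu^{\mathfrak b'}$. This proves the first claim. The two Gaussian laws are therefore equivalent, and their covariances differ by a smooth kernel. The resulting change in the normalization (C1) is cancelled by the change in $r_g$.

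(2) This is the Cameron–Martin formula for $\nu^{\mathfrak b}$, multiplied by the density of $\widehat\nu$.

(3) Use the same $\mathfrak b$ for both metrics. Then $k$ is unchanged, $r_{g'}=r_g+\varphi$, and $\mathrm{vol}_{g'}=e^{n\varphi}\mathrm{vol}_g$.

(4) Take $\beta_i=\psi_i\mathrm{vol}_g$ for an orthonormal basis $(\psi_i)$ of the kernel. The factor $e^{\mathfrak b/2}$ cancels the Gaussian density of the kernel component. ∎

We fix one normalization of $\widehat\nu$ in each conformal class. Since $\widehat\nu$ and $\mathbf P=\nu^{\mathfrak b}$ have the same null sets, almost sure statements will be proved under $\mathbf P$.

## 2. Random GJMS operators

Write $\mu=\mu^h_g$, and let $K$ be the operator on $L^2(\mu)$ with kernel $k$. Since $\mu$ is Frostman, the map $x\mapsto k(x,\cdot)\in L^2(\mu)$ is continuous. In particular $K$ is Hilbert–Schmidt.

For $f\in L^2(\mu)$, the measure $f\mu$ has finite logarithmic energy. It thus lies in the dual of $H$, with squared norm $\langle f,Kf\rangle$. By duality, restriction of smooth functions extends to a compact operator $\iota:H\to L^2(\mu)$ with dense range, and
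$$\iota^*f=\mathsf k(f\mu),\qquad \iota\iota^*=K.$$

For a compact self-adjoint operator $A$, let $N_A(\lambda)$ be the number of its eigenvalues in $[1/\lambda,\infty)$.

**Theorem 2.1.** *For almost every $h$ the following hold.*

1. *The map $\iota$ is injective. The form $(\iota u,\iota v)\mapsto\mathfrak p(u,v)$ is closed and bounded below on $L^2(\mu)$. Its operator satisfies $\mathsf P^h_{e^{2\varphi}g}=\mathsf P_g^{h+\vartheta\varphi}$.*
2. *The operator $\mathsf P^h_g$ has discrete spectrum $(\lambda_j)$, with as many negative and zero eigenvalues as $P_g$. The function $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$ satisfies $|N-N_K|\le r$ on $(0,\infty)$.*
3. *The semigroup $e^{-t\mathsf P^h_g}$ has a kernel that is continuous on $(0,\infty)\times M\times M$.*

*Proof.* (1) The orthogonal projection onto $\ker\iota$ is the strong limit of $e^{-t\iota^*\iota}$ as $t\to\infty$, so it is measurable in $h$. It is unchanged by smooth shifts of $h$, which multiply $\mu$ by a function bounded above and below. By the Gaussian zero–one law [Bog, §2.5], $\ker\iota$ is almost surely a fixed subspace.

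Let $u$ belong to it, and let smooth $u_j$ converge to $u$ in $H$. Since $\mathbf E\mu$ is comparable to $\mathrm{vol}_g$, Fatou's lemma gives $\mathbf E\|\iota v\|^2\le C\|v\|^2_{L^2}$ for all $v\in H$. Hence
$$\|u_j\|_{L^2}^2\le C\,\mathbf E\|\iota u_j\|^2=C\,\mathbf E\|\iota(u_j-u)\|^2\to0,$$
and $u=0$.

As $\mathfrak b$ has finite rank and $\iota$ is injective, weak compactness gives $\mathfrak b(u,u)\le\frac12\|u\|_H^2+C\|\iota u\|^2$. So $\mathfrak p(u,u)+C\|\iota u\|^2$ is equivalent to $\|u\|_H^2$, which proves closedness and semiboundedness. The transformation rule follows from Theorem 1.2(3).

(2) The embedding $\iota$ is compact, and the operator of $\mathfrak p+\mathfrak b$ is $K^{-1}$. All claims follow from the min–max principle.

(3) Let $\iota u_j$ be orthonormal eigenfunctions. Then $\|u_j\|_H^2\le C(1+|\lambda_j|)$ and
$$\iota u_j=\lambda_jK\iota u_j+\sum_i\langle u_j,\beta_i\rangle\,\mathsf k\beta_i .$$
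The right-hand side is continuous and bounded by $C(1+|\lambda_j|)$. By (2), $\sum_j(1+|\lambda_j|)^{-2}<\infty$. The eigenfunction expansion of the heat kernel therefore converges locally uniformly. ∎

## 3. Spectral asymptotics in flat space

Fix $p\in(1,2]$ with $p<2n/\gamma^2$, and write $\tau=\tau(p)>0$. The exponent $q$ always satisfies $1\le q<\frac n{n-1}$.

### 3.1 Counting functions

For a function $f$ on $(0,\infty)$ and a compact operator $A$ with singular values $s_j$, put
$$\|f\|_q=\Big(\int_0^\infty|f|^q\frac{d\lambda}{\lambda^2}\Big)^{1/q},\qquad \langle f\rangle_\Lambda=\frac1\Lambda\int_0^\Lambda|f|\,d\lambda,\qquad [A]_q=\sum_js_j^{1/q}.$$
Then $\|f(a\,\cdot)\|_q=a^{1/q}\|f\|_q$ and $\langle f\rangle_\Lambda\le\Lambda^{1/q}\|f\|_q$. The quantity $[\,\cdot\,]_q$ is subadditive [McC], and $[\,\cdot\,]_1$ is the trace norm.

**Lemma 3.1.** *Let $A,B$ be compact and self-adjoint.*

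1. $\|N_A-N_B\|_q\le[A-B]_q$.
2. *If $A,B\ge0$ and $A-B$ is trace class, then $\int(N_A-N_B)\lambda^{-2}d\lambda=\operatorname{tr}(A-B)$.*
3. $\langle N_A-N_B\rangle_\Lambda\le\Lambda\|A-B\|\max\{N_A(\Lambda),N_B(\Lambda)\}$.

*Proof.* Part (2) is Krein's trace formula [Yaf, Ch. 8].

Part (1) is the bound of [CHN]. If $A-B\ge0$ has rank one, then $N_A-N_B\in\{0,1\}$ by interlacing, and its integral against $\lambda^{-2}d\lambda$ is at most $\|A-B\|$. In general, add the rank-one spectral components of $A-B$ one at a time, and use the triangle inequality and Fatou's lemma.

For (3), let $a_j,b_j$ be the positive eigenvalues in decreasing order, padded with zeros. Then
$$\Lambda\langle N_A-N_B\rangle_\Lambda=\sum_j|\Lambda\wedge a_j^{-1}-\Lambda\wedge b_j^{-1}|.$$
Each non-zero term is at most $\Lambda^2\|A-B\|$. ∎

### 3.2 Cutting logarithmic kernels

Let $I=[0,1)^n$, and let $\mathcal D_i$ be its half-open dyadic subcubes of side $2^{-i}$. A *Whitney pair* of level $i$ consists of $R,R'\in\mathcal D_i$ whose closures are disjoint while those of their parents meet. The products $R\times R'$ partition $I^2$ minus the diagonal.

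A set $V\subset I$ is *regular* if $\partial V$ meets $O(2^{i(n-1)})$ cubes of $\mathcal D_i$. A kernel $f$ is *logarithmic* if, near $\bar I^2$,
$$|f|\le C\log\frac C{|x-y|},\qquad|\nabla^lf|\le C_l|x-y|^{-l}\quad(l\ge1).$$

**Lemma 3.2.** *Let $\mathfrak m$ be a Frostman measure on $I$, and let $F$ be the operator on $L^2(\mathfrak m)$ with kernel $f$.*

1. *Let $R,R'$ be cubes of side $\ell$. If $|\nabla^lf|\le C_lA\ell^{-l}$ for all $l\ge0$ on the $\ell/4$-neighbourhood of $R\times R'$, then $[1_RF1_{R'}]_q\le C(A\,\mathfrak m(R\cup R'))^{1/q}$.*
2. *If $|f|\le C\log(C/|x-y|)$ and $f=0$ for $|x-y|>C2^{-J}$, where $J\ge1$, then $\|F\|\le C\sum_{i\ge J}i\max_{R\in\mathcal D_i}\mathfrak m(R)$.*
3. *Let $f$ be logarithmic, and let $\mathfrak m$ be random with $\mathbf E\mathfrak m\le a\,dx$. For regular $V$ we have $\mathbf E[1_VF1_{I\setminus V}]_q^q\le Ca$. For $q>1$,*
$$\Big(\mathbf E\Big[F-\sum_{S\in\mathcal D_m}1_SF1_S\Big]_q^q\Big)^{1/q}\le Ca^{1/q}(1+m)\,2^{mn(1-1/q)}.$$

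*Proof.* (1) Multiply $f$ by a cutoff and expand it in a Fourier series at scale $\ell$. The coefficients are $A$ times a rapidly decreasing sequence. Each mode gives a rank-one operator of norm at most $\mathfrak m(R\cup R')$.

(2) Apply Schur's test and sum over dyadic shells.

(3) Suppose that $n_i$ Whitney pairs of level $i$ contribute. By (1) and Minkowski's inequality, the $L^q(\mathbf P)$-norm in question is at most
$$C\sum_in_i\big((1+i)\,a\,2^{-in}\big)^{1/q}.$$
In the first case the contributing pairs lie within $C2^{-i}$ of $\partial V$, so $n_i\le C2^{i(n-1)}$. In the second case $n_i\le C\min\{2^{in},2^{m+i(n-1)}\}$. Since $n/q>n-1$, both claims follow. ∎

### 3.3 The scale-invariant model

Let $G$ be a constant positive definite matrix. All constants below are uniform for $G$ in a given compact set. Choose a smooth radial $\rho\ge0$ with $\int\rho^2=1$, and put $\rho_G=(\det G)^{1/4}\rho(G^{1/2}\cdot)$. We take the support of $\rho$ so small that every $\rho_G$ is supported in $B_{1/2}(0)$. With a white noise $W$, set
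$$X_t(x)=\int_0^t\!\!\int_{\mathbb R^n}e^{ns/2}\rho_G(e^s(x-y))\,W(dy,ds),\qquad X=X_\infty. \tag{3.1}$$
The covariance of $X_t$ is $c_t(x-y)$, where $c_t(x)=\int_0^t(\rho_G*\rho_G)(e^sx)\,ds$.

The function $c=c_\infty$ is supported in the unit ball, and $c+\log|G^{1/2}\cdot|$ is smooth. Moreover
$$c_t(0)=t,\qquad c-c_t=c(e^t\cdot),\qquad \hat c(\xi)\asymp(1+|\xi|)^{-n}.$$
In particular the Cameron–Martin space of $X$ is $H^{n/2}(\mathbb R^n)$.

In this section $\mu$ is the chaos of $X$, and $\mathcal F_t$ is generated by the noise up to time $t$. We put $\mu_t=\mathbf E[\mu\mid\mathcal F_t]=e^{\gamma X_t-\gamma^2t/2}dx$.

Let $S=x_S+e^{-t}I$ be a cube. Given $\mathcal F_t$, the pull-back of $\mu|_S$ to $I$ is $e^{\gamma\phi_S}$ times an independent copy of $\mu$, where
$$\phi_S(x)=X_t(x_S+e^{-t}x)-\vartheta t .$$

Let $K_S[\mathfrak m]\ge0$ be the operator on $L^2(S,\mathfrak m)$ with kernel $c(e^t(x-y))$, and let $N_S[\mathfrak m]$ be its counting function. For $b\in\{2,3\}$ put
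$$D_S[\mathfrak m]=N_S[\mathfrak m]-\frac{\lambda\,\mathfrak m(S)}{n_\gamma},\qquad \zeta^b_S[\mathfrak m]=N_S[\mathfrak m]-\sum_{S'}N_{S'}[\mathfrak m],$$
where $S'$ runs through the partition of $S$ into $b^n$ equal cubes. We omit $\mathfrak m$ if $\mathfrak m=\mu$, and $b$ if $b=2$. For smooth $\phi$, write $|\phi|_*=\|\nabla\phi\|_{C^n([-1,2]^n)}$.

**Lemma 3.3.**

1. *If $\mathfrak m$ is a random Frostman measure with $\mathbf E\mathfrak m\le a\,dx$ on $S$, then*
$$\mathbf E\|\zeta_S^b[\mathfrak m]\|_q^q\le Ca|S|,\qquad\int\zeta^b_S[\mathfrak m]\,\frac{d\lambda}{\lambda^2}=\mathfrak m(S)\log b.$$
2. $\mathbf E\sum_{S\in\mathcal D_j}N_S(\lambda)\le C\lambda^p2^{-j\tau}$.
3. *For Borel $V\subset I$ and $t=j\log2$, we have $\mathbf E|\mu(V)-\mu_t(V)|\le C2^{-j\tau/p}$.*
4. $\mathbf E\big[(1+|\phi_S|_*)^q\sup_Ie^{\gamma\phi_S}\big]\le C|S|$.

*Proof.* (1) By scaling we may take $S=I$. The difference $K_I-\bigoplus K_{S'}$ has two parts. The off-diagonal blocks of $K_I$ are controlled by Lemma 3.2(3) and have trace zero. The diagonal blocks have the smooth kernel $c_{\log b}$. They are controlled by Lemma 3.2(1) and have total trace $\mathfrak m(I)\log b$. Now apply Lemma 3.1(1) and (2).

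(2) Split $K_S$ into Whitney blocks. Those of level $i$ form a bounded number of orthogonal direct sums, one for each relative position of $R$ and $R'$. By Lemma 3.2(1) with $q=1$, the Schatten $p$-norm of $K_S$ is at most
$$C\sum_{i\ge j}(1+i-j)\Big(\sum_{R\in\mathcal D_i,\,R\subset S}\mu(R)^p\Big)^{1/p}.$$
By (C2) and Minkowski's inequality, $\mathbf E\operatorname{tr}K_S^p\le C2^{-j(n+\tau)}$. Finally, $N_S(\lambda)\le\lambda^p\operatorname{tr}K_S^p$.

(3) Given $\mathcal F_t$, the restriction $\mu|_S$ to a cube $S\in\mathcal D_j$ depends only on the remaining noise within distance $2^{-j-1}$ of $S$. So $\mathcal D_j$ splits into boundedly many classes of conditionally independent cubes. In each class we use the von Bahr–Esseen inequality [vBE]:
$$\mathbf E\Big|\sum Y_i\Big|^s\le2\sum\mathbf E|Y_i|^s\qquad\text{for independent centered }Y_i,\quad1\le s\le2 .$$
This gives $\mathbf E|\mu(V)-\mu_t(V)|^p\le C\sum_S\mathbf E\mu(S)^p\le C2^{-j\tau}$.

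(4) We have $\mathbf Ee^{\gamma\phi_S(0)}=|S|$ and $\sup_I\phi_S\le\phi_S(0)+C|\phi_S|_*$. All derivatives of positive order of $c_t(e^{-t}\cdot)$ are bounded uniformly in $t$. Thus $|\phi_S|_*$ has uniformly Gaussian tails. Tilting by $e^{\gamma\phi_S(0)}$ shifts $\nabla\phi_S$ by a deterministic function of bounded $C^n$-norm, and the claim follows. ∎

### 3.4 Smooth weights and the renewal equation

Put $\mathsf n_\phi=\mathbf EN_I[e^{\gamma\phi}\mu]$ and $\mathsf n=\mathsf n_0$.

**Lemma 3.4.** *For smooth $\phi$,*
$$\mathsf n_\phi(\lambda)=\int_I\mathsf n(\lambda e^{\gamma\phi(x)})\,dx+e_\phi(\lambda),$$
*where $\|e_\phi\|_q\le C|\phi|_*\sup_Ie^{\gamma\phi/q}$ and $\int e_\phi\,\lambda^{-2}d\lambda=0$.*

*Proof.* By telescoping and Lemma 3.3(2), $\mathsf n_\phi=\sum_j\sum_{S\in\mathcal D_j}\mathbf E\zeta_S[e^{\gamma\phi}\mu]$. Apply the same identity to the constant weights $\phi(x)$. Since $\mu$ is stationary, we obtain $e_\phi=\sum_j\sum_{S\in\mathcal D_j}e_S$ with
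$$e_S=\frac1{|S|}\int_S\Big(\mathbf E\zeta_S[e^{\gamma\phi}\mu]-\mathbf E\zeta_S[e^{\gamma\phi(x)}\mu]\Big)dx .$$
By Lemma 3.3(1), $\int e_S\,\lambda^{-2}d\lambda=0$.

Fix $x\in S\in\mathcal D_j$. Let $\psi=\chi\cdot(\phi-\phi(x))$, where $\chi$ is a cutoff at scale $2^{-j}$ that equals one on $S$. By scaling, both $\sup|\psi|$ and $\|\psi\|_{H^{n/2}}$ are at most $\varkappa=C2^{-j}|\phi|_*$. Let $\hat\psi$ be the Gaussian variable associated with $\psi$, so that $\mathbf E[\hat\psi X(y)]=\psi(y)$. Differentiating the Cameron–Martin formula, we see that the integrand of $e_S$ equals
$$\int_0^1\mathbf E\big[\hat\psi\,\zeta_S[\mathfrak m_s]\big]\,ds,\qquad \mathfrak m_s=e^{\gamma\phi(x)+\gamma s\psi}\mu .$$

Put $A=\sup_Ie^{\gamma\phi}$. By (C1), on $S$ we have
$$\mathbf E\big[|\hat\psi|\,\mathfrak m_s(dy)\big]\le A\,\mathbf E|\hat\psi+\gamma\psi(y)|\,dy\le CA\varkappa\,dy.$$
Now use Hölder's inequality, and apply Lemma 3.3(1) under the probability proportional to $|\hat\psi|\,d\mathbf P$:
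$$\big\|\mathbf E[\hat\psi\,\zeta_S[\mathfrak m_s]]\big\|_q^q\le(\mathbf E|\hat\psi|)^{q-1}\,\mathbf E\big[|\hat\psi|\,\|\zeta_S[\mathfrak m_s]\|_q^q\big]\le C\varkappa^qA|S| .$$
Hence $\sum_S\|e_S\|_q\le C|\phi|_*A^{1/q}\sum_j2^{j(n-1-n/q)}<\infty$. The case $q=1$ justifies termwise integration. ∎

**Proposition 3.5.** *For $q>1$ we have $\|\mathsf n-\lambda/n_\gamma\|_q\le C$.*

*Proof.* Let $b\in\{2,3\}$ and $t=\log b$, and let $Z_t$ be centered Gaussian with variance $t$. Each of the $b^n$ subcubes $S$ of $I$ satisfies $\mathbf EN_S=\mathbf E\mathsf n_{\phi_S}$. Lemma 3.4 gives the renewal equation
$$\mathsf n(\lambda)=b^n\,\mathbf E\,\mathsf n\big(\lambda e^{\gamma(Z_t-\vartheta t)}\big)+f_b(\lambda),\qquad f_b=\mathbf E\zeta^b_I+\sum_S\mathbf Ee_{\phi_S}. \tag{3.2}$$
By Lemmas 3.3 and 3.4, $\|f_b\|_q\le C$ for every $q$ in our range, and $\int f_b\lambda^{-2}d\lambda=\log b$.

Write $\tilde f(s)=\int f\lambda^{-s-1}d\lambda$. Lemma 3.3(2) holds for every exponent in $(1,p]$, so $\tilde{\mathsf n}$ converges for $1<\Re s<p$. By (3.2), $|f_b|\le C\lambda^p$. Together with Hölder's inequality on $[1,\infty)$, this shows that $\tilde f_b$ is holomorphic in the strip $1-\frac1n<\Re s<p$ and bounded on closed substrips. Transforming (3.2) gives
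$$\tilde{\mathsf n}(s)=\frac{\tilde f_b(s)}{1-b^{-\tau(s)}},\qquad b=2,3 .$$

This continues $\tilde{\mathsf n}$ meromorphically to the strip. Since $\log2/\log3$ is irrational, the two denominators vanish together only if $\tau(s)=0$, that is, at $s=1$. As $\tau'(1)=n_\gamma$ and $\tilde f_b(1)=\log b$, the pole there is simple with residue $1/n_\gamma$.

The function $\mathsf n-f_2$ is continuous and has transform $2^{-\tau(s)}\tilde{\mathsf n}(s)$. This has Gaussian decay in the vertical direction, because $\Re\tau(\sigma+iy)=\tau(\sigma)+\gamma^2y^2/2$. Mellin inversion and a shift of the contour give
$$|\mathsf n(\lambda)-f_2(\lambda)-\lambda/n_\gamma|\le C_\sigma\lambda^\sigma\qquad\text{for all }\lambda>0,\quad 1-\tfrac1n<\sigma<1 .$$
Take $\sigma<1/q$ for $\lambda\ge1$, and $\sigma>1/q$ for $\lambda\le1$. ∎

### 3.5 Concentration

**Proposition 3.6.** *Let $q>1$ and $\Lambda\ge2$.*

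1. *For $S\in\mathcal D_m$, we have $\mathbf E\langle D_S\rangle_\Lambda\le C(m+\log\Lambda)(\Lambda|S|)^{1/q}$.*
2. *For regular $V$, we have $\mathbf E\langle D_I[1_V\mu]\rangle_\Lambda\le C\Lambda^{1/q}\log\Lambda$.*

*Proof.* (1) For $T\in\mathcal D_j$ put
$$\Gamma_T=\mathbf E[D_T\mid\mathcal F_{j\log2}]=\mathsf n_{\phi_T}-\frac\lambda{n_\gamma}\int_Ie^{\gamma\phi_T}dx.$$
Lemma 3.4, Proposition 3.5 and Lemma 3.3(4) give $\mathbf E\|\Gamma_T\|_q^q\le C|T|$. Summing over the children $T'$ of $T$, define
$$\eta_T=\zeta_T+\sum_{T'}\Gamma_{T'}-\Gamma_T .$$
Then $\mathbf E\|\eta_T\|_q^q\le C|T|$. Since $D_T=\zeta_T+\sum D_{T'}$, the variable $\eta_T$ is centered given $\mathcal F_{j\log2}$. Moreover, for $J>m$,
$$D_S=\Gamma_S+\sum_{j=m}^{J-1}\ \sum_{T\in\mathcal D_j,\,T\subset S}\eta_T+\sum_{T\in\mathcal D_J,\,T\subset S}(D_T-\Gamma_T).$$

The $\eta_T$ of one level are conditionally independent within the classes used for Lemma 3.3(3). Since $q\le2$, the von Bahr–Esseen inequality gives $\mathbf E\|\sum_T\eta_T\|_q^q\le C|S|$ for each level. The last sum is bounded by Lemma 3.3(2) and (3). Altogether,
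$$\mathbf E\langle D_S\rangle_\Lambda\le CJ(\Lambda|S|)^{1/q}+C\Lambda^22^{-J\tau/p}.$$
Choose $J$ to be a large multiple of $m+\log\Lambda$.

(2) Call a dyadic cube *mixed* if it meets both $V$ and $I\setminus V$. Subdividing only the mixed cubes, we get
$$D_I[1_V\mu]=\sum_{T\text{ mixed}}\zeta_T[1_V\mu]+\sum_{S\subset V\text{ maximal}}D_S .$$
Indeed, the mixed cubes of level $J$ leave an error of expectation at most $C\lambda^p2^{-J\tau}+C\lambda2^{-J}$, which tends to zero. Each sum has $O(2^{j(n-1)})$ terms of level $j$. Apply Lemma 3.3(1) and part (1), and use $n/q>n-1$. ∎

## 4. Weyl's law on manifolds

**Theorem 4.1.** *Let $(M,g)$ be any closed manifold of even dimension $n$, and let $0<\gamma<\sqrt{2n}$. Put $\delta=1/n$ if $(M,g)$ is locally conformally flat, and $\delta=1/(2n)$ otherwise. For almost every $h$ and every $\varepsilon>0$, the remainder*
$$D(\lambda)=N(\lambda)-\frac{\mu^h_g(M)}{n-\gamma^2/2}\,\lambda$$
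*satisfies, as $\Lambda,\lambda\to\infty$,*
$$\frac1\Lambda\int_0^\Lambda|D|\,d\lambda=O(\Lambda^{1-\delta+\varepsilon}),\qquad D(\lambda)=O(\lambda^{1-\delta/2+\varepsilon}).$$
*Consequently, as $t\to0$,*
$$\operatorname{tr}e^{-t\mathsf P_g^h}=\frac{\mu_g^h(M)}{(n-\gamma^2/2)\,t}+O(t^{-1+\delta-\varepsilon}).$$

Here again $\mu=\mu_g^h$. For random variables indexed by $\Lambda\in\{2,4,8,\dots\}$, write $Y_\Lambda\prec y_\Lambda$ if almost surely $Y_\Lambda=O(\Lambda^\varepsilon y_\Lambda)$ for all $\varepsilon>0$. By Borel–Cantelli, this follows from the same bound on $\mathbf EY_\Lambda$.

### 4.1 Reduction to a chart

The heat trace estimate follows from the averaged bound by taking the Laplace transform.

So does the pointwise bound, by monotonicity of $N$. If $|D(\lambda)|=y$, then $|D|\ge y/2$ on an adjacent interval of length at least $c\min\{y,\lambda\}$. Hence $y\min\{y,\lambda\}=O(\lambda^{2-\delta+\varepsilon})$.

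To prove the averaged bound, cover $M$ by finitely many small geodesic balls and remove from each the earlier ones. Every resulting piece $U$ is a regular set, compactly contained in $(0,1)^n$, in a chart whose image contains $[-1,2]^n$. If $M$ is locally conformally flat, we use conformal charts.

By Lemma 3.2(1) and (3), $[1_UK1_{M\setminus U}]_q<\infty$ almost surely. Put $K_U=1_UK1_U$. In view of Lemma 3.1(1) and Theorem 2.1(2), it remains to prove
$$\big\langle N_{K_U}-\lambda\mu(U)/n_\gamma\big\rangle_\Lambda\prec\Lambda^{1-\delta}. \tag{4.1}$$

### 4.2 The locally conformally flat case

Take $G=\mathrm{Id}$ in (3.1). On a neighbourhood of $\bar I$, the covariance forms of $h$ and $X$ are both equivalent to the squared $H^{-n/2}$-norm. They differ by a smooth kernel, which is a Hilbert–Schmidt perturbation. By the Feldman–Hájek theorem [Bog], the two fields have equivalent laws there.

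By (C1), the two measures are the same function of the respective fields, up to a smooth deterministic weight. A Cameron–Martin shift removes this weight. Thus the law of $\mu|_U$ is equivalent to that of the flat chaos restricted to $U$.

Since $k(x,y)-c(x-y)$ is smooth, $[K_U-K_I[1_U\mu]]_q<\infty$. Now (4.1) follows from Lemma 3.1(1) and Proposition 3.6(2) on letting $q\uparrow\frac n{n-1}$.

### 4.3 The general case

*Coupling.* Define $X^\circ$ by (3.1), with the matrix $G(x)$ of the metric in place of $G$, and let $\mu^\circ$ be its chaos. Its covariance is the pseudodifferential operator with amplitude
$$\int_0^\infty e^{-ns}\,\hat\rho_{G(x)}(e^{-s}\xi)\,\hat\rho_{G(y)}(e^{-s}\xi)\,ds .$$
This is homogeneous of degree $-n$ up to a rapidly decreasing term. By Plancherel's formula, the principal symbol is $a_n^{-1}(\det G)^{-1/2}|G^{-1/2}\xi|^{-n}$. This is also the principal symbol of the kernel (1.2).

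Choose smooth $\chi,\chi'$ with $\chi^2+\chi'^2=1$, where $\chi$ is supported in the chart and equals one near $\bar I$. Let $h'$ be an independent copy of $h$. The covariance operator $\mathsf c$ of $\chi X^\circ+\chi'h'$ on $M$ is non-negative and has the same principal symbol as $\mathsf k$. By Seeley's theorem on complex powers [Shu], $\mathsf k^{1/2}-\mathsf c^{1/2}$ has order $-n/2-1$.

Apply both square roots to one white noise on $M$, and then sample $W$ from its conditional law. This couples $h$ and $X^\circ$ so that $h-X^\circ\in C^\alpha$ near $\bar I$ for all $\alpha<1$. (Couplings up to a Hölder function appear in [JSW], under stronger regularity assumptions.) The two covariances also differ by a $C^\alpha$ kernel. By (C1),
$$\mu=w\,\mu^\circ\quad\text{on }I,$$
with a random positive function $w$ that lies in $C^\alpha(\bar I)$ for all $\alpha<1$. Lemma 3.3(3) holds for $\mu^\circ$, with the same proof.

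*Freezing the measure.* Let $\ell=2^{-m}\asymp\Lambda^{-1/(2n)}$, and let $J$ be an integer close to a large multiple of $\log\Lambda$. For $S\in\mathcal D_m$ put $G_S=G(x_S)$. Let $X^S$ and $\mu^S$ be the field and chaos built from $G_S$ and the same noise $W$. Define
$$\mathfrak m=1_U\mu,\qquad \mathfrak m'=\sum_{S\in\mathcal D_m,\,S\subset U}w(x_S)\,1_S\,\mu^S .$$
We claim that
$$\sum_{R\in\mathcal D_{2J}}|\mathfrak m(R)-\mathfrak m'(R)|\prec\ell. \tag{4.2}$$

The cubes $S$ meeting $\partial U$ have total expected mass $O(\ell)$. Replacing $w$ by $w(x_S)$ costs $O(\ell^\alpha)$. It remains to compare $\mu^\circ$ with $\mu^S$.

For $x\in S$, the variables $X^\circ_t(x)$ and $X^S_t(x)$ both have variance $t$, and their difference has variance $\sigma^2\le C\ell^2t$. Tilting by the first variable shows that the densities of $\mu^\circ_t$ and $\mu^S_t$ have $L^1(\mathbf P)$-distance
$$\mathbf E\big|1-e^{\gamma\sigma Z_1-\gamma^2\sigma^2/2}\big|\le\gamma\sigma .$$
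With $t=j\log2$, Lemma 3.3(3) now gives
$$\mathbf E\sum_S\sum_{R\in\mathcal D_{2J},\,R\subset S}|\mu^\circ(R)-\mu^S(R)|\le C\ell\sqrt j+C2^{2Jn-j\tau/p}.$$
Taking for $j$ a large multiple of $J$ proves (4.2).

*Comparison rules.* Write $A\sim B$ if $\langle N_A-N_B\rangle_\Lambda\prec\Lambda^{1-1/(2n)}$. By Lemma 3.1, each of the following conditions implies $A\sim B$:

- **(a)** $[A-B]_q\prec\ell^{-n(1-1/q)}$ for all $q\in(1,\frac n{n-1})$;
- **(b)** $[A-B]_1\prec\ell$;
- **(c)** $\|A-B\|\prec\Lambda^{-3}$, with $B\ge0$ and $\operatorname{tr}B\prec1$.

For (c), note that eventually $N_A(\Lambda)\le N_B(2\Lambda)\le2\Lambda\operatorname{tr}B$.

*Freezing the kernel.* On each $S$ we form $c$, $c_t$ and $K_S$ with the matrix $G_S$. Let $B[\mathfrak m]$ be the direct sum over $S$ of the operators on $L^2(S,\mathfrak m)$ with kernels $c_{(J-m)\log2}((x-y)/\ell)$. Then $B[\mathfrak m]\ge0$ and $\operatorname{tr}B[\mathfrak m]\le J\,\mathfrak m(I)$.

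By Lemma 3.2(3) and rule (a), $K_U\sim\bigoplus_S1_SK_U1_S$. On $S\times S$ write
$$k(x,y)=c((x-y)/\ell)+\sigma_S+f_S,\qquad f_S=k(x,y)+\log|G_S^{1/2}(x-y)|-\omega(x_S,x_S).$$

The kernel $\sigma_S$ is smooth, with $|\nabla^l\sigma_S|\le C_l(1+m)\ell^{-l}$. By Lemma 3.2(1) and Hölder's inequality, these terms satisfy (a).

By (1.2), $|\nabla^lf_S|\le C_l\ell^\alpha|x-y|^{-l}$ near $S\times S$, for all $l\ge0$. The Whitney blocks of the $f_S$ of level at most $J$ therefore have total trace norm at most $CJ\ell^\alpha\mu(I)$. They satisfy (b).

After removing these terms, the difference from $B[\mathfrak m]$ consists of the remaining blocks of $f_S$ and the kernel $c(2^J(x-y))$. Lemma 3.2(2) applies to it. By (C2),
$$\mathbf E\max_{R\in\mathcal D_i}\mu(R)\le C2^{-i\tau/p},$$
so (c) holds if $J/\log\Lambda$ is large enough. The same tail estimate applies to $\mathfrak m'$, since $w$ is bounded. Hence
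$$K_U\sim B[\mathfrak m],\qquad \bigoplus_SK_S[\mathfrak m']\sim B[\mathfrak m'].$$

*Changing the measure.* Write the kernel of the $S$-block of $B$ as $\langle v_x,v_y\rangle$, with vectors $v_x$ in a Hilbert space. These satisfy $\|v_x\|^2\le J$ and $\|v_x-v_y\|\le C2^J|x-y|$. The block has the same non-zero eigenvalues as $\int_Sv_x\otimes v_x\,\mathfrak m(dx)$, and likewise for $\mathfrak m'$.

Freeze $v_x$ on the cubes of $\mathcal D_{2J}$. This shows that the two direct sums of such integrals differ in trace norm by at most
$$J\sum_{R\in\mathcal D_{2J}}|\mathfrak m(R)-\mathfrak m'(R)|+CJ2^{-J}\big(\mathfrak m(I)+\mathfrak m'(I)\big).$$
By (4.2) and rule (b), $B[\mathfrak m]\sim B[\mathfrak m']$.

*Conclusion.* We have shown that $K_U\sim\bigoplus_SK_S[\mathfrak m']$. Also $|\mathfrak m'(I)-\mu(U)|\prec\ell$ by (4.2). Finally, for $S\subset U$ we have $D_S[\mathfrak m'](\lambda)=D_S[\mu^S](w(x_S)\lambda)$. Once $\log\Lambda\ge\max w$, it follows that
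$$\sum_{S\subset U}\langle D_S[\mathfrak m']\rangle_\Lambda\le\frac{\log\Lambda}{\min w}\sum_{S\subset U}\langle D_S[\mu^S]\rangle_{\Lambda\log\Lambda}\prec\ell^{-n}(\Lambda\ell^n)^{1/q},$$
by Proposition 3.6(1). Letting $q\uparrow\frac n{n-1}$ yields (4.1) with $\delta=1/(2n)$. This completes the proof of Theorem 4.1. ∎

## 5. The Polyakov–Liouville measure

For $m>0$ and $\Theta\in\mathbb R$, define on an arbitrary manifold
$$d\nu^*_g(h)=\exp\big(-\Theta\langle h,Q_g\mathrm{vol}_g\rangle-m\,\mu^h_g(M)\big)\,d\widehat\nu(h).$$
On admissible manifolds this is a constant multiple of the adjusted measure of [DHKS, §6.3]. There, part (1) below and finiteness for $\Theta\int Q_g\,d\mathrm{vol}_g<0$ are proved.

**Theorem 5.1.**

1. *If $\Theta=a_n\vartheta$, $g'=e^{2\varphi}g$ and $Th=h-\vartheta\varphi$, then*
$$\nu^*_{g'}=\exp\Big(\vartheta^2\Big[\tfrac12\mathfrak p(\varphi,\varphi)+a_n\int\varphi Q_g\,d\mathrm{vol}_g\Big]\Big)\,T_*\nu^*_g .$$
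2. *The measure $\nu_g^*$ is finite if and only if $P_g\ge0$ and*
$$\Theta\int uQ_g\,d\mathrm{vol}_g<0\qquad\text{for all }u\in\ker P_g\text{ with }u\ge0,\ u\ne0. \tag{5.1}$$

*Proof.* (1) Apply (1.3) with $\psi=-\vartheta\varphi$. By Theorem 1.2(3), $\mu_{g'}^{Th}=\mu_g^h$. By (1.1),
$$\Theta\langle Th,Q_{g'}\mathrm{vol}_{g'}\rangle=\Theta\langle Th,Q_g\mathrm{vol}_g\rangle+\vartheta\,\mathfrak p(Th,\varphi).$$
The terms $\vartheta\,\mathfrak p(h,\varphi)$ cancel, and what remains is the stated factor.

(2) Put $L(u)=-\Theta\int uQ_g\,d\mathrm{vol}_g$, and let $Z>0$ be the total mass of $\nu^*_g$.

*Necessity.* Suppose $Z<\infty$. By (1.3), for every smooth $\psi$,
$$Z=\int\exp\Big(-\mathfrak p(h,\psi)-\tfrac12\mathfrak p(\psi,\psi)+L(\psi)+m\int(1-e^{\gamma\psi})\,d\mu_g^h\Big)\,d\nu_g^*(h).$$
If $\mathfrak p(\psi,\psi)<0$ for some $\psi$, subtract a constant to make $\psi\le0$. The integrand for $t\psi$ then tends to infinity pointwise as $t\to\infty$, which contradicts Fatou's lemma.

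If $u$ violates (5.1), take $\psi=-u$. By (C3), $\mu^h_g$ has full support. The integrand is therefore strictly greater than one, again a contradiction.

*Sufficiency.* Write $h=h_0+u$ as in Theorem 1.2(4). By (5.1), each unit vector $u\in\ker P_g$ has $L(u)<0$ or $\max u>0$. By compactness, there are $c>0$ and finitely many balls $B_i$ such that each unit vector has $L(u)\le-c$ or satisfies $u\ge c$ on some $B_i$.

Using $e^{-y}\le C_ay^{-a}$ with $a$ large, we obtain for all $u\in\ker P_g$
$$\exp\Big(L(u)-m\int e^{\gamma u}d\mu^{h_0}_g\Big)\le e^{-c|u|}+Ce^{-|u|}\sum_i\mu_g^{h_0}(B_i)^{-a}.$$
Integration over $u$ gives
$$Z\le C\,\mathbf E\Big[e^{-\Theta\langle h_0,Q_g\mathrm{vol}_g\rangle}\Big(1+\sum_i\mu_g^{h_0}(B_i)^{-a}\Big)\Big].$$
This is finite by the Cauchy–Schwarz inequality and (C3). ∎

**Example 5.2.** Let $\Sigma$ be a hyperbolic surface of genus two, and let $M=\Sigma\times\Sigma\times\Sigma$. Then $\mathrm{Ric}_g=-g$, and the formulas of [Gov] give
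$$P_g=(-\Delta)\big(-\Delta-\tfrac45\big)\big(-\Delta-\tfrac65\big),\qquad Q_g=-\tfrac{24}{25}.$$
The spectral gap $\lambda_1(\Sigma)$ is continuous on the connected Teichmüller space. It takes arbitrarily small values [Bus], and it exceeds $3$ on the Bolza surface [SU]. So it takes every value in $(0,3]$. Let $\Theta>0$.

- If $\lambda_1(\Sigma)=\frac65$, then $P_g\ge0$ and $\dim\ker P_g\ge4$. The manifold is not admissible, yet $\nu^*_g$ is finite.
- If $\frac45<\lambda_1(\Sigma)<\frac65$, then $P_g$ has a negative eigenvalue. The measure $\nu^*_g$ is infinite, although the total $Q$-curvature is negative.

## 6. Outlook: the optimal remainder

Theorem 5.1 is sharp, and the leading term in Theorem 4.1 is obtained with no geometric hypothesis. We do not determine the exact order of the remainder.

On surfaces we expect the averaged exponent $1/2$ to be optimal, since the proof writes $D(\lambda)$ as a sum with about $\lambda$ relevant centered terms. This is only a heuristic. We also do not know whether $\delta=1/n$ holds without local conformal flatness, or whether the averaged bounds hold pointwise.
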